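\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\leps}{\lvert\log\eps\rvert}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spt}{spt}

\title[Potential energy and integrality]{Potential energy and integrality of higher-dimensional Ginzburg--Landau vortices}
\author{Claude}
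\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solutions of the complex Ginzburg--Landau equations on an $n$-manifold, $n\ge3$, with energy $O(\leps)$ concentrate along a stationary rectifiable $(n-2)$-varifold. Pigati and Stern showed that its density $\theta$ lies in $\{1\}\cup[2,\infty)$ and need not be an integer. We prove a sharp quantization law that holds at every multiplicity: between $\theta$ and the density of the normalized potential energy there is always an integer, with the same parity as the degree. We deduce that $\theta\in\{1\}\cup[3,\infty)$ where the degree is odd, and $\theta\in\{2\}\cup[4,\infty)$ where it vanishes. As an application, the energy of min-max solutions on a closed manifold concentrates entirely on a stationary \emph{integral} varifold, as $\eps\to0$ outside a set of density zero in the variable $\log\leps$.
\end{abstract}

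\maketitle

\section{Introduction}

\subsection{Energy concentration and the integrality problem}
Let $(M,g)$ be a Riemannian manifold of dimension $n\ge3$. We consider smooth maps $u:M\to\C$ solving
\begin{equation}\label{gl}
\eps^2\Delta u=-(1-|u|^2)u,
\end{equation}
that is, critical points of
\[
E_\eps(u)=\int_M e_\eps(u),\qquad e_\eps(u)=\frac{|du|^2}{2}+\frac{W(u)}{\eps^2},\qquad W(u)=\frac{(1-|u|^2)^2}{4}.
\]
To a solution $u_\eps$ we attach its normalized energy and potential measures
\[
\mu_\eps:=\frac{e_\eps(u_\eps)}{\pi\leps}\vol,\qquad \lambda_\eps:=\frac{2W(u_\eps)}{\pi\eps^2}\vol .
\]
For the standard planar vortex of degree one, both tend to a unit Dirac mass as $\eps\to0$ \cite{BBH,BMR}. In higher dimension their limits are described by the work of Lin--Rivi\`ere \cite{LR2}, Bethuel--Brezis--Orlandi \cite{BBO}, Bethuel--Orlandi--Smets \cite{BOS} and Stern \cite{St2}, which we use in the following form.

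\begin{theorem}[{\cite[Theorem 1.1]{PS}}]\label{asymp}
Let $u_\eps$ solve \eqref{gl} on a manifold without boundary, for metrics $g_\eps$ converging smoothly to $g_0$, with energy $O(\leps)$ on compact sets. Along a subsequence,
\[
\mu_\eps\rightharpoonup\mu=|V|+f\vol_{g_0},\qquad \lambda_\eps\rightharpoonup\lambda .
\]
Here $f\ge0$ is smooth, $V$ is a stationary rectifiable $(n-2)$-varifold with density at least $c(n)>0$ on $S:=\spt|V|$, and locally $\lambda\le C|V|$. For each $\beta\in(0,1)$, the sets $\{|u_\eps|\le\beta\}$ converge to $S$ locally in the Hausdorff sense.
\end{theorem}

The varifold $V$ is integral when the solutions are minimizers \cite{LR1}, and the analogous statement holds for all solutions in the plane \cite{CM}. Stern \cite{St1,St2} constructed min-max solutions with $V\neq0$ on closed manifolds (see also \cite{Ch}), and asked whether $V$ is integral for them \cite[Remark 1.4]{St1}.

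For general solutions, Pigati and Stern \cite{PS} proved that the density of $V$ lies in $\{1\}\cup[2,\infty)$ almost everywhere. By rescaling the helical solutions of \cite{DDMR}, they also showed that each of these values occurs. To our knowledge, this has remained the best available information on the density, even for min-max solutions. Later quantization and rigidity results concern minimizers \cite{CFW}, particular entire solutions \cite{CP}, or stable solutions in the plane \cite{LZ}.

\subsection{Quantization and integrality results}
Along a further subsequence, the Jacobians $\frac1\pi du_\eps^1\wedge du_\eps^2$ converge distributionally to a two-form $J$ with measure coefficients, dual to an integral cycle \cite{JS}. Locally $|J|\le C\lambda$ (see Section \ref{sec.prelim}). We can therefore write
\[
|V|=\theta\,\cH^{n-2}\res S,\qquad \lambda=w\,\cH^{n-2}\res S,\qquad |J|=\kappa\,\cH^{n-2}\res S .
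\]
We call $\theta$ the \emph{energy density}, $w$ the \emph{potential density}, and the integer $\kappa\ge0$ the \emph{degree}. Our first result relates the three.

\begin{theorem}\label{main}
In the setting of Theorem \ref{asymp}, at $|V|$-a.e.\ point there is an integer $N\equiv\kappa\pmod 2$ such that
\begin{equation}\label{sandwich}
\max\{w,\kappa\}\le N\le\theta .
\end{equation}
Moreover,
\begin{equation}\label{gaps}
\theta\in\{1\}\cup[3,\infty)\ \text{ if $\kappa$ is odd},\qquad \theta\in\{2\}\cup[4,\infty)\ \text{ if }\kappa=0 .
\end{equation}
\end{theorem}

In the cases not covered by \eqref{gaps} we have $\theta\ge\kappa\ge2$, so Theorem \ref{main} contains the gap theorem of \cite{PS}. The bound $w\le\lfloor\theta\rfloor$ is attained for every $\theta\in\{1\}\cup[2,\infty)$, and every value in $\{1\}\cup[3,\infty)$ occurs with odd degree (Remark \ref{sharp}).

From \eqref{sandwich} we read off the optimal constant in $\lambda\le C|V|$, together with a criterion for integrality.

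\begin{corollary}\label{criterion}
We always have $\lambda\le|V|\le\mu$. If $\lambda=\mu$, then $f=0$, the varifold $V$ is integral, and $\theta\equiv\kappa\pmod2$ almost everywhere.
\end{corollary}

On a closed manifold, this criterion is met along any curve of critical values, for most $\eps$. We say that a set $\mathcal E\subset(0,1)$ has \emph{density one} if $\{\log\leps:\eps\in\mathcal E\}$ has asymptotic density one at $+\infty$.

\begin{theorem}\label{curve}
Let $(M^n,g)$ be closed, $n\ge3$. For small $\eps>0$, let $c(\eps)=O(\leps)$ be a locally absolutely continuous function such that each $c(\eps)$ is the energy of some solution of \eqref{gl}. Then there is a set $\mathcal E$ of density one with the following property. For any sequence $\eps\to0$ in $\mathcal E$ and any solutions $u_\eps$ with $E_\eps(u_\eps)=c(\eps)$, every subsequential limit satisfies
\[
\mu=\lambda=|V|,\qquad V\text{ is integral},\qquad \theta\equiv\kappa\pmod 2 .
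\]
\end{theorem}

Since $E_\eps\le E_{\eps'}\le(\eps/\eps')^2E_\eps$ for $\eps'\le\eps$, the min-max values over any class independent of $\eps$ are locally Lipschitz in $\eps$. In particular, let $\Gamma$ be the class of continuous maps $\Phi$ from the closed unit disk to $H^1(M;\C)$ with $\Phi(a)\equiv a$ for $|a|=1$, and put
\[
c_{\rm mm}(\eps):=\inf_{\Phi\in\Gamma}\sup_a E_\eps(\Phi(a)).
\]
On a closed oriented manifold, Stern \cite{St1,St2} showed that $c_{\rm mm}(\eps)$ is the energy of a solution and that $C^{-1}\leps\le c_{\rm mm}(\eps)\le C\leps$ for small $\eps$. Theorem \ref{curve} therefore answers his question, up to the exceptional set of parameters.

\begin{corollary}\label{minmax}
Let $(M^n,g)$ be closed and oriented, $n\ge3$. As $\eps\to0$ in a set of density one, the normalized energy measures of any solutions at the level $c_{\rm mm}(\eps)$ subconverge to the weight of a nonzero stationary integral $(n-2)$-varifold, with no diffuse part.
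\end{corollary}

The existence of such varifolds is known by other methods \cite{Alm,PS1}; what is new is that the Ginzburg--Landau construction produces them. We are not able to remove the exceptional set. Nor do we settle the question, raised in \cite{PS}, of whether a bound on the Morse index alone forces integrality.

\subsection{Ideas of the proofs}
After a blow-up, the energy concentrates on a plane. On a typical transverse slice, group the vortices into clusters at scale $\eps^\tau$, and let $\cN(\tau)$ be the sum of the squared degrees of the clusters. This is an integer with the parity of $\kappa$. The energy identity of \cite[Proposition 3.4]{PS} can be read as $\theta=\int_0^1\cN(\tau)\,d\tau$.

We show that the sum of the density ratios of the clusters decreases at the rate $\cN(\tau)$ on a logarithmic scale. By the monotonicity formula, $\cN(\tau)$ then bounds the potential energy near the slice, on average over scales. In \cite[Section 4]{PS} this was done for a single cluster, under a low-density assumption. Our use of good slices and of the Hodge decomposition also follows that paper.

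The scales at which $\cN\le\theta$ depend on the slice, so these bounds cannot simply be integrated. Instead, a stopping-time argument finds a slice near which the potential density stays almost as large as $w$ at all scales. If there were no admissible integer between $w$ and $\theta$, then $\cN$ would exceed $\theta$ at all scales on this slice, which is impossible.

For Theorem \ref{curve} we differentiate in the parameter, as in Struwe's monotonicity trick \cite{Str} and the entropy condition of Rivi\`ere's viscosity method \cite{Riv}. There the trick bounds a penalization term from above, whereas we need a lower bound. With $L=\leps$, the total masses of $\pi\lambda_\eps$ and $\pi\mu_\eps$ are $dc/dL$ and $c/L$. These agree on average because $c/L$ is bounded. Corollary \ref{criterion} gives an asymptotic inequality between them, so they agree asymptotically for most $L$.

\section{Preliminary reductions and estimates}\label{sec.prelim}

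Throughout, $m:=n-2$ and $L:=\leps$. We write $x=(y,z)\in\R^m\times\R^2$, and set $P:=\R^m\times\{0\}$ and $Q:=[0,1)^m$. Euclidean balls, planar disks and geodesic balls are denoted by $B_r$, $D_r$ and $\cB_r$. We put $D:=D_1(0)$, and $\omega_m$ is the volume of the unit $m$-ball. We often drop the index $\eps$, and write $\cV:=\{|u|\le\frac12\}$. The known estimates \eqref{mono}--\eqref{bos.loc} are recalled in the appendix.

\subsection{Reduction to flat sequences}
The one-form $ju:=u^1du^2-u^2du^1$ is coclosed by \eqref{gl}. Fix a smooth function $\chi$ with $\chi=1$ near $0$ and $\chi(t)=t^{-2}$ for $t\ge\frac12$, and let
\[
\hat\jmath:=\chi(|u|)\,ju,\qquad J_\eps:=\tfrac1{2\pi}\,d\hat\jmath .
\]
Outside $\cV$ we have $\hat\jmath=d\arg u$. Hence the integral of $J_\eps$ over a disk whose boundary avoids $\cV$ is the degree of $u$ on that boundary. From $|\hat\jmath-ju|\le C\,|1-|u|^2|\,|du|$ and \eqref{ptwise} we get
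\begin{equation}\label{J.bd}
\spt J_\eps\subseteq\cV,\qquad |J_\eps|+|\hat\jmath-ju|^2\le C\,W(u)/\eps^2 .
\end{equation}
Also $\hat\jmath-ju\to0$ in $L^1_{\rm loc}$, by Cauchy--Schwarz. Thus $J_\eps\rightharpoonup J$ as measures, and $|J|\le C\lambda$ locally.

We will use the following elementary fact:
\begin{equation}\label{const}
\parbox{0.82\textwidth}{a closed two-form $\omega$ with measure coefficients, supported in $P$, is a constant multiple of $\delta_P:=(\cH^m\res P)\,dz^1\wedge dz^2$.}
\end{equation}
Indeed, differentiating $z^a\omega=0$ gives $dz^a\wedge\omega=0$ for $a=1,2$. So $\omega=\nu\,dz^1\wedge dz^2$ for a measure $\nu$, and $d\omega=0$ gives $\nabla_y\nu=0$.

\begin{definition}
A \emph{flat sequence} is a sequence of solutions $u_\eps$, defined on balls exhausting $\R^n$ with metrics converging smoothly to the Euclidean one, such that
\[
\mu_\eps\rightharpoonup\theta\,\cH^m\res P,\qquad \lambda_\eps\rightharpoonup w\,\cH^m\res P,\qquad J_\eps\rightharpoonup\kappa\,\delta_P
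\]
for constants $\theta>0$ and $w,\kappa\ge0$.
\end{definition}

For such a sequence, $\cV\to P$ locally by Theorem \ref{asymp}. So, for small $\eps$ and bounded $y$, the number $\kappa$ is the degree of $u$ on $\{y\}\times\partial D$.

It suffices to prove Theorem \ref{main} for flat sequences. Indeed, at $|V|$-a.e.\ $x$ the set $S$ has an approximate tangent plane, and $x$ is a Lebesgue point for the densities of $|V|$, $\lambda$ and $J$. Dilate by $1/r_\eps$ in normal coordinates at $x$, where $r_\eps\to0$ sufficiently slowly; in particular, $\log r_\eps/\log\eps\to0$. The diffuse part of $\mu$ disappears in the limit. By \eqref{const}, in suitable coordinates we obtain a flat sequence with parameter $\eps/r_\eps$ and constants $\theta(x),w(x),\kappa(x)$.

\subsection{Estimates for flat sequences}
We fix a flat sequence until the end of Section \ref{sec.proof}. The next two lemmas are variants of \cite[Lemmas 2.2, 2.3 and 2.5]{PS}.

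The stress-energy tensor of a solution is divergence-free. Whenever the energy is $O(L)$ and the metrics tend to the Euclidean one, this gives
\begin{equation}\label{stress}
\int\Big(e_\eps(u)\operatorname{div}X-\sum_{a,b}\partial_aX^b\,\langle\partial_au,\partial_bu\rangle\Big)dx=o(L)\,\|X\|_{C^1},
\end{equation}
uniformly for vector fields $X$ supported in a fixed compact set.

\begin{lemma}\label{tangential}
We have $\int|\nabla_yu|^2=o(L)$ on compact sets, and
\[
F_\eps(y):=\frac1{\pi L}\int_De_\eps(u)(y,z)\,dz\to\theta\quad\text{in }L^1_{\rm loc}(\R^m).
\]
\end{lemma}

\begin{proof}
Take $X=\phi(x)\,(0,z)$ in \eqref{stress}, with $\phi\ge0$. The terms containing $\nabla\phi$ carry a factor $z$, so they are $o(L)$. Thus $\int\phi\,(2e_\eps(u)-|\nabla_zu|^2)=o(L)$, which gives the first claim.

Next take $X=\psi(y)\zeta(z)\,\partial_{y^k}$, where $\zeta\in C_c^\infty(D)$ is nonnegative and equals $1$ near $0$. By the first claim, the functions $\tilde F_\eps:=\frac1{\pi L}\int\zeta e_\eps(u)\,dz$ satisfy
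\[
\Big|\int\tilde F_\eps\,\partial_k\psi\Big|\le o(1)\,\|\nabla\psi\|_\infty
\]
for $\psi$ supported in a fixed ball. By Allard's strong constancy lemma \cite[Theorem 1.(4)]{All}, nonnegative functions that are bounded in $L^1$ and have this property approach constants in $L^1_{\rm loc}$. Since $\tilde F_\eps\rightharpoonup\theta$ and $F_\eps-\tilde F_\eps\to0$ in $L^1_{\rm loc}$, the second claim follows.
\end{proof}

Fix a cutoff $\varphi\in C_c^\infty(\R^n)$ equal to $1$ near $Z:=[-2,3]^m\times\overline D_2$. Let $G$ be the Newtonian kernel and $d^*$ the Euclidean codifferential, and define
\[
A:=2\pi\,d^*\big(G*(\varphi J_\eps)\big).
\]
Thus $A$ is the convolution of $\varphi J_\eps$ with a kernel that is homogeneous of degree $1-n$.

\begin{lemma}\label{biot}
We have $\int_Z\big|e_\eps(u)-\frac12|A|^2\big|=o(L)$.
\end{lemma}

\begin{proof}
By \eqref{ptwise}, $\big||du|^2-|ju|^2\big|\le|d|u||^2+CW(u)/\eps^2+C$. In view of \eqref{bos} and \eqref{J.bd}, it is then enough to show that $\|\hat\jmath-A\|^2_{L^2(Z)}=o(L)$.

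The field $Y:=\sqrt{\det g_\eps}\,g_\eps^{-1}ju$, viewed as a Euclidean one-form, is coclosed. On $\spt\varphi$ it satisfies $\|\hat\jmath-Y\|_{L^2}^2=o(L)$. The Hodge decomposition of $\varphi\hat\jmath$ reads
\[
\varphi\hat\jmath=A+dG*d^*\big(\varphi(\hat\jmath-Y)\big)+d^*G*(d\varphi\wedge\hat\jmath)-dG*\langle d\varphi,Y\rangle .
\]
The second term is an orthogonal projection of $\varphi(\hat\jmath-Y)$, so its $L^2$ norm is $o(L^{1/2})$. Since $d\varphi$ vanishes near $Z$, the last two terms are bounded on $Z$ by $C\|du\|_{L^1(\spt\varphi)}$. This is $o(L^{1/2})$, because the energy concentrates on a Lebesgue null set.
\end{proof}

We also need to replace the potential energy by a bounded function on $Q$.

\begin{lemma}\label{q.lem}
Let $\alpha\in(0,1)$ and $s:=\eps^\alpha$, and let $U$ be the closed $s$-neighborhood of $\cV$. There are a constant $\Lambda$, depending on $\alpha$, and functions $0\le q_\eps\le\Lambda$ vanishing outside $Q$, such that $\int q_\eps\to w$ and
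\begin{equation}\label{q.bd}
\int_{B_r(y)}q_\eps\le\lambda_\eps\big(U\cap(B_{r+\sqrt m\,s}(y)\times D)\big)\quad\text{for }y\in Q,\ 0<r\le1 .
\end{equation}
\end{lemma}

\begin{proof}
We first show that $\lambda_\eps(Z\setminus U)\to0$. Let $B=B_s(x)$ with $x\in Z\setminus U$. On $B$ we can write $u=\varrho e^{i\phi}$ with $\frac12<\varrho<2$. Setting $\sigma:=1-\varrho$, we have
\[
\operatorname{div}(\varrho^2\nabla\phi)=0,\qquad -\Delta\sigma+\eps^{-2}\varrho(1+\varrho)\,\sigma=\varrho\,|\nabla\phi|^2
\]
in the metric $g_\eps$. Meyers' reverse H\"older inequality \cite{Mey} for the first equation, together with $E_\eps(u;B)\le Cs^mL$, gives a fixed $\gamma\in(0,2)$ such that
\[
\int_{\frac12B}|\nabla\phi|^{2+\gamma}\le C(L/s^2)^{\gamma/2}E_\eps(u;B).
\]
Test the second equation with $\sigma$ times the square of a cutoff. Since $|\nabla\phi|\le C/\eps$, we obtain
\[
\int_{\frac14B}\frac{\sigma^2}{\eps^2}\le\frac C{s^2}\int_B\sigma^2+C\eps^2\int_{\frac12B}|\nabla\phi|^4\le C\Big(\frac{\eps\sqrt L}{s}\Big)^{\gamma}E_\eps(u;B).
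\]
Summing over a cover with bounded overlap gives $\lambda_\eps(Z\setminus U)\le C\eps^{\gamma(1-\alpha)}L^2\to0$. In particular, $\lambda_\eps(U\cap(Q\times D))\to w$.

Now divide $Q$ into dyadic cubes $Q'$ with side length in $(s/2,s]$, and set
\[
q_\eps:=\min\big\{\Lambda,\ |Q'|^{-1}\lambda_\eps(U\cap(Q'\times D))\big\}\quad\text{on }Q' .
\]
Then \eqref{q.bd} is clear. Cover $U\cap(Q'\times D)$ by balls of radius $s$ centered in this set, whose doubles have bounded overlap. The doubles lie in $9Q'\times D$, since $\cV\to P$. So \eqref{bos.loc} yields
\[
\lambda_\eps(U\cap(Q'\times D))\le C_\alpha\int_{9Q'}F_\eps\le 9^mC_\alpha\theta\,|Q'|+C_\alpha\int_{9Q'}|F_\eps-\theta| .
\]
With $\Lambda:=9^mC_\alpha\theta$, Lemma \ref{tangential} shows that the truncation removes a total mass $o(1)$.
\end{proof}

\section{Energy and potential on good slices}\label{sec.slices}

Consider the continuous functions of $y$
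\[
p_\eps:=\int_D\frac{2W(u)}{\pi\eps^2}\,dz,\qquad
h_\eps:=|F_\eps-\theta|+\frac1L\int_D\Big(|\nabla_yu|^2+\big|e_\eps(u)-\tfrac12|A|^2\big|\Big)dz .
\]
In $L^1([-1,2]^m)$ the first is bounded and the second tends to zero. Choose $\delta_\eps\to0$ such that $\|h_\eps\|_{L^1}=o(\delta_\eps)$.

\begin{definition}
Given $K>0$, the set $\cG_{\eps,K}$ of \emph{good slices} consists of those $y\in Q$ for which
\[
\fint_{B_r(y)}h_\eps\le\delta_\eps\quad\text{and}\quad\fint_{B_r(y)}p_\eps\le K\qquad\text{for all }0<r\le1 .
\]
\end{definition}

By the Hardy--Littlewood maximal inequality,
\begin{equation}\label{many}
|Q\setminus\cG_{\eps,K}|\le C_0/K+o(1),
\end{equation}
with $C_0$ independent of $K$.

In this section we fix $K$, a sequence $y=y_\eps\in\cG_{\eps,K}$ and an exponent $\alpha\in(0,1)$, and we set $s:=\eps^\alpha$. Constants denoted by $C_K$ do not depend on $\alpha$. Letting $r\to0$ in the definition gives $h_\eps(y)\le\delta_\eps$ and $p_\eps(y)\le K$. Since $|z|=o(1)$ on $\cV\cap\spt\varphi$, the bounds \eqref{J.bd} and \eqref{bos} imply
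\begin{equation}\label{morrey}
\int_{B_r(y)\times\R^2}|\varphi J_\eps|\le C_K\,r^m\quad\text{for all }r>0 .
\end{equation}

\begin{lemma}\label{cone.lem}
Along a subsequence, there are a constant $C_1\ge2$ and a fixed number of points $z_1,\dots,z_k\in D$, depending on $\eps$, with the following properties. They tend to $0$, they satisfy $|z_i-z_j|/s\to\infty$ for $i\ne j$, and the function $\rho(z):=\min_i|z-z_i|$ obeys
\begin{equation}\label{cone}
\rho(z')\le C_1s+o(1)\,|y'-y|\quad\text{uniformly for }(y',z')\in\cV\cap\spt\varphi .
\end{equation}
\end{lemma}

\begin{proof}
Let $(y',z')\in\cV\cap\spt\varphi$ be any sequence with $r:=|y'-y|\in[s,\frac14]$. We claim that $\cV$ contains a point at distance $o(r)$ from $(y,z')$. Rescale $B_{2r}(y,z')$ to $B_2$. The new parameter $\tilde\eps=\eps/r$ has $\lvert\log\tilde\eps\rvert\ge(1-\alpha)L$. As $y$ is good, the rescaled maps $\tilde u$ have energy $O(L)$ and satisfy $\int|\nabla_y\tilde u|^2=o(L)$.

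Apply Theorem \ref{asymp} to these maps. By \eqref{stress} with $X=\phi\,\partial_{y^a}$, the limit measure is invariant along $P$, and hence so is its singular part $|\tilde V|$. The support of $|\tilde V|$ contains a point of $P\cap\partial B_1$, so it contains the origin. The claim now follows from the Hausdorff convergence in Theorem \ref{asymp}. It holds uniformly, since the sequence was arbitrary.

Iterate the claim until the distance from the slice drops below $s$. Summing a geometric series, we find $(y'',z'')\in\cV$ with $|y''-y|<s$ and $|z''-z'|=o(r)$.

Let $z_1,\dots,z_k$ be a maximal $2s$-separated subset of the projection of $\cV\cap(B_s(y)\times D)$ to $D$. This projection is nonempty, by the previous step and $\cV\to P$. The balls of radius $s$ about the corresponding points of $\cV$ are disjoint and lie in $B_{2s}(y)\times D$. By \eqref{clear}, each carries energy at least $c(1-\alpha)s^mL$. Since $y$ is good, $k$ is bounded.

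We have proved \eqref{cone} with $C_1=2$ when $|y'-y|\le\frac14$. For the other points it is immediate, as $\rho(z')=o(1)$. Finally, pass to a subsequence along which $k$ is constant and all ratios $|z_i-z_j|/s$ converge in $[0,\infty]$. Keep one point from each group with finite ratios, and enlarge $C_1$.
\end{proof}

Let $\kappa_i$ be the degree of $u(y,\cdot)$ on $\partial D_{2C_1s}(z_i)$. Then $\sum_i\kappa_i=\kappa$ and $|\kappa_i|\le Cp_\eps(y)\le CK$. Along a further subsequence, the $\kappa_i$ are constant and the limits
\[
t_{ij}:=\lim_{\eps\to0}\frac{\log|z_i-z_j|}{\log\eps}\in[0,\alpha]\qquad(i\ne j)
\]
exist. Put $t_{ii}:=\infty$. For $\tau\in(0,\alpha)$, the condition $t_{ij}>\tau$ defines an equivalence relation, whose classes we call the \emph{$\tau$-clusters}. Define the step function
\[
\cN(\tau):=\sum_{i,j:\ t_{ij}>\tau}\kappa_i\kappa_j=\sum_{\tau\text{-clusters }I}\Big(\sum_{i\in I}\kappa_i\Big)^2 .
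\]
Its values are integers, and
\begin{equation}\label{parity}
\cN\ge\kappa,\qquad\cN\equiv\kappa\pmod2 .
\end{equation}

With $\beta_0=\frac12$, the next estimate is essentially \cite[Proposition 3.2]{PS}. The strict improvement is needed for the case $\kappa=0$ of \eqref{gaps}.

\begin{lemma}\label{deg.lem}
There is $\beta_0=\beta_0(n)>\frac12$ such that $\liminf_{\eps\to0}p_\eps(y)\ge\beta_0\sum_i|\kappa_i|$.
\end{lemma}

\begin{proof}
The function $b:=1-|u|^2$ solves $\eps^2\Delta b=2|u|^2b-2\eps^2|du|^2$. By \eqref{ptwise}, for a large constant $C$ the function $\tilde b:=b+C\eps^2$ is positive and dominates both $|b|$ and $\eps^2|du|^2$. Hence $|\eps^2\Delta\tilde b|\le5\tilde b$. The Harnack inequality and the gradient estimate at scale $\eps$ then give $|db|\le C(n)\tilde b/\eps$.

Fix $\delta>0$. On $\{b\ge\delta\}$ we have
\[
|\det\nabla_zu|\le\tfrac12|\nabla_zu|^2\le(\tfrac12+o(1))\,b/\eps^2 .
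\]
On $\{\delta\le b\le\frac12\}$ we also have $|\det\nabla_zu|\le|\nabla|u||\,|\nabla u|\le C(n)\,b^{3/2}/\eps^2$. This is at most $b/(4\eps^2)$ if $b\le b_0$, for some $b_0=b_0(n)\in(0,\frac12)$. Therefore
\[
\frac{2W(u)}{\eps^2}=\frac{b^2}{2\eps^2}\ge(1-o(1))\,(1+\mathbf 1_{\{b\le b_0\}})\,b\,|\det\nabla_zu|\quad\text{on }\{b\ge\delta\}.
\]

By \eqref{cone}, the balls of radius $s$ centered on the circles $\{y\}\times\partial D_{2C_1s}(z_i)$ avoid $\cV$. Theorem \ref{asymp}, applied at scale $s$, shows that $|u|\to1$ uniformly on these circles. So almost every value $a$ with $1-|a|^2\ge\delta$ is taken at least $|\kappa_i|$ times in the $i$-th disk. The area formula gives
\[
p_\eps(y)\ge(1-o(1))\sum_i|\kappa_i|\int_\delta^1(1+\mathbf 1_{\{b\le b_0\}})\,b\,db .
\]
Letting $\eps\to0$ and then $\delta\to0$, we obtain the claim with $\beta_0=(1+b_0^2)/2$.
\end{proof}

\begin{lemma}\label{far.lem}
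Let $\tau\in(0,\alpha)$ and $a,b>0$. Uniformly for $|y'-y|\le a\eps^\tau$,
\[
\frac1{2\pi L}\int_{D\cap\{\rho\ge b\eps^\tau\}}|A(y',z)|^2\,dz\to\int_0^\tau\cN .
\]
\end{lemma}

\begin{proof}
We compare $A$ with $A^0(z):=\sum_i\kappa_i\,d\arg(z-z_i)$. Take any sequence of points $(y',z)$ with $|y'-y|\le a\eps^\tau$, $z\in D$ and $r:=\rho(z)\ge b\eps^\tau$. Dilate by $1/r$ about $(y,z)$. Along a subsequence, $(y',z)$ tends to a point of $P$, and $(z_i-z)/r$ tends to some $\zeta_i\in\R^2\cup\{\infty\}$ with $|\zeta_i|\ge1$.

Let $\tilde J$ be the rescaling of $\varphi J_\eps$. Since $s/r\to0$, \eqref{cone} shows that its support accumulates only on the planes $\R^m\times\{\zeta_i\}$. In particular, the support stays away from the point of evaluation. By \eqref{morrey}, $|\tilde J|(B_R)\le C_KR^m$ for all $R$. As the kernel has degree $1-n$, it follows that $r|A(y',z)|$ is bounded, and that the region outside a large ball $B_R$ contributes $O(1/R)$ to it.

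Suppose in addition that $r\to0$. Then the cutoff disappears, and every limit of $\tilde J$ is closed. By \eqref{const}, such a limit has constant multiplicity on each plane. This multiplicity is the degree of $u$ around the plane, which can be computed on the slice through $y$. Hence
\[
\tilde J\rightharpoonup\sum_{\zeta_i\ne\infty}\kappa_i\,\delta_{\R^m\times\{\zeta_i\}} .
\]
The kernel applied to $\delta_{\R^m\times\{\zeta\}}$ gives $d\arg(z-\zeta)$, so $r\,|A(y',z)-A^0(z)|\to0$.

Thus $\rho\,|A-A^0|$ is bounded on the region in question, and tends to zero uniformly where $\rho\le1/L$. The integral of $\rho^{-2}$ is $O(L)$ over $D\cap\{\rho\ge b\eps^\tau\}$ and $O(\log L)$ over $D\cap\{\rho\ge1/L\}$. Therefore $\int|A-A^0|^2\,dz=o(L)$ over the former set. Finally,
\[
\int_{D\cap\{\rho\ge b\eps^\tau\}}\frac{(z-z_i)\cdot(z-z_j)}{|z-z_i|^2\,|z-z_j|^2}\,dz=2\pi\log\frac1\ell+O(1),\qquad\ell:=\max\{b\eps^\tau,|z_i-z_j|\}.
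\]
Indeed, the part inside $D_{2\ell}(z_i)$ contributes $O(1)$, and outside this disk the integrand is $|z-z_i|^{-2}+O(\ell|z-z_i|^{-3})$. So the limit in the statement equals $\sum_{i,j}\kappa_i\kappa_j\min\{\tau,t_{ij}\}=\int_0^\tau\cN$.
\end{proof}

\begin{proposition}\label{energy.prop}
Let $\tau\in(0,\alpha)$ differ from all the $t_{ij}$. For each $\tau$-cluster $I$, choose $i\in I$ and put $x_I:=(y,z_i)$. Then, for any fixed $a>0$ and $r=a\eps^\tau$,
\begin{equation}\label{balls}
\sum_I\frac{\mu_\eps(\cB_r(x_I))}{\omega_mr^m}\to\theta-\int_0^\tau\cN .
\end{equation}
Moreover,
\begin{equation}\label{identity}
\int_0^\alpha\cN\le\theta\le\int_0^\alpha\cN+C_K(1-\alpha).
\end{equation}
\end{proposition}

\begin{proof}
Since $y$ is good, Lemma \ref{far.lem} gives, for any fixed $a',b'>0$,
\[
\frac{\mu_\eps(B_{a'r}(y)\times\{\rho<b'r\})}{\omega_m(a'r)^m}\to\theta-\int_0^\tau\cN .
\]
Points in the same cluster are at distance $o(r)$, and points in different clusters are at distance much larger than $r$. So the balls $\cB_r(x_I)$ are disjoint. For any $\eta\in(0,1)$, eventually
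\[
B_{(1-\eta)r}(y)\times\{\rho<\eta r/2\}\subseteq\bigcup_I\cB_r(x_I)\subseteq B_{(1+\eta)r}(y)\times\{\rho<2r\}.
\]
Letting $\eta\to0$ proves \eqref{balls}. Its left-hand side is nonnegative, so letting $\tau\uparrow\alpha$ gives the first inequality in \eqref{identity}.

For the second inequality, put $r=\eps^\tau$ and $\nu_t(z):=t^{-m}\int_{B_t(y,z)}|\varphi J_\eps|$. By the definition of $A$, the bound \eqref{morrey} and $|J_\eps|\le C\eps^{-2}$,
\[
|A(y,z)|\le C\int_0^\infty\nu_t(z)\frac{dt}{t^2},\qquad \nu_t\le C_K\min\Big\{1,\frac{t^2}{\eps^2}\Big\},\qquad\int_D\nu_t\,dz\le C_Kt^2 .
\]
The range $t>r$ contributes at most $C_K/r$ to $|A|$, and the square of this has bounded integral over $\{\rho<r\}$. For the remaining range,
\[
\int_D\Big(\int_0^r\nu_t\,\frac{dt}{t^2}\Big)^2dz\le2\int_0^r\frac{\sup\nu_t}{t^2}\Big(\int_0^tC_K\,dt'\Big)dt\le C_K\Big(1+\log\frac r\eps\Big).
\]
Hence $\int_{\{\rho<r\}}|A(y,z)|^2\,dz\le C_K(1-\tau)L+O(1)$. On the other hand, $h_\eps(y)\to0$ gives $\frac1{2\pi L}\int_D|A(y,z)|^2\,dz\to\theta$. We conclude by Lemma \ref{far.lem}, letting $\tau\uparrow\alpha$.
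\end{proof}

\begin{proposition}\label{pot.prop}
Let $q_\eps$ be as in Lemma \ref{q.lem}. If $[\tau_1,\tau_2]\subset(0,\alpha)$ contains none of the $t_{ij}$, then
\[
\limsup_{\eps\to0}\frac1L\int_{\eps^{\tau_2}}^{\eps^{\tau_1}}\Big(\fint_{B_r(y)}q_\eps\Big)\frac{dr}r\le\int_{\tau_1}^{\tau_2}\cN .
\]
\end{proposition}

\begin{proof}
The clusters are the same for all $\tau\in[\tau_1,\tau_2]$, so we can use the same centers $x_I$ throughout. Fix $a>1$. By \eqref{cone}, the set $U\cap(B_{r+\sqrt m\,s}(y)\times D)$ lies in $\{\rho\le o(r)\}$, uniformly for $r\in[\eps^{\tau_2},\eps^{\tau_1}]$. It is therefore covered by the balls $\cB_{ar}(x_I)$, and \eqref{q.bd} gives
\[
\fint_{B_r(y)}q_\eps\le a^m\sum_I\frac{\lambda_\eps(\cB_{ar}(x_I))}{\omega_m(ar)^m}.
\]
Integrate the monotonicity formula \eqref{mono} at each $x_I$ between the radii $a\eps^{\tau_2}$ and $a\eps^{\tau_1}$, and evaluate the boundary terms by \eqref{balls}. This bounds the upper limit in the statement by
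\[
a^m\Big[\Big(\theta-\int_0^{\tau_1}\cN\Big)-\Big(\theta-\int_0^{\tau_2}\cN\Big)\Big].
\]
It remains to let $a\downarrow1$.
\end{proof}

\section{From slices to the quantization law}\label{sec.proof}

Write $\mathbb A_rq(y):=\fint_{B_r(y)}q$, and let $\mathbb E_kq(y)$ be the average of $q$ over the dyadic cube of side $2^{-k}$ containing $y$. Define $k(r)$ by $2^{-k(r)}\le r<2^{1-k(r)}$. The following standard fact lets us pass between the two kinds of averages.

\begin{lemma}\label{dyadic}
If $0\le q_\eps\le\Lambda$ and $q_\eps$ vanishes outside $Q$, then
\[
\frac1L\int_\eps^1\|\mathbb A_rq_\eps-\mathbb E_{k(r)}q_\eps\|_{L^1}\,\frac{dr}r\to0 .
\]
\end{lemma}

\begin{proof}
Write $q=q_\eps$, fix an integer $\ell\ge1$, and suppose $k=k(r)\ge\ell$. Only the cubes meeting $\partial B_r(y)$ contribute to $\mathbb A_r(q-\mathbb E_{k+\ell}q)(y)$. Also, $\mathbb A_r\mathbb E_{k-\ell}q=\mathbb E_{k-\ell}q$ except within distance $r$ of the faces of the subcubes of $Q$ of side $2^{\ell-k}$. Both errors are at most $C\Lambda2^{-\ell}$ in $L^1$, so
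\[
\|\mathbb A_rq-\mathbb E_kq\|_{L^1}\le C\Lambda2^{-\ell}+2\|\mathbb E_{k+\ell}q-\mathbb E_{k-\ell}q\|_{L^2}.
\]
By orthogonality of martingale differences, the squares of the last norms sum over $k$ to at most $2\ell\Lambda^2$. The quantity in the statement is thus at most $C\Lambda(2^{-\ell}+\sqrt{\ell/L}+\ell/L)$. Let $\eps\to0$ and then $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N$ be the largest integer with $N\le\theta$ and $N\equiv\kappa\pmod2$, so that $\theta<N+2$. Along any sequence of good slices, \eqref{parity} and \eqref{identity} give $\theta\ge\alpha\kappa$ for all $\alpha<1$. Hence $N\ge\kappa$.

\smallskip
\emph{The bound $w\le N$.} Suppose instead that $N<w'<w$ for some $w'$. Fix $\alpha<1$ with $\alpha(N+2)>\theta$, and take $q_\eps$ and $\Lambda$ from Lemma \ref{q.lem}. Let
\[
T_\eps:=\{y\in Q:\ \mathbb E_kq_\eps(y)>w'\text{ for all }k\ge0\}.
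\]
The set $Q\setminus T_\eps$ is the disjoint union of the maximal dyadic subcubes of $Q$ on which the average of $q_\eps$ is at most $w'$. Thus $\int q_\eps\le w'+\Lambda|T_\eps|$, and
\[
\liminf_{\eps\to0}|T_\eps|\ge(w-w')/\Lambda .
\]
By \eqref{many}, we can fix $K$ so large that $|T_\eps\cap\cG_{\eps,K}|$ stays bounded away from zero. Lemma \ref{dyadic} then provides points $y=y_\eps\in T_\eps\cap\cG_{\eps,K}$ such that
\[
\frac1L\int_\eps^1|\mathbb A_rq_\eps(y)-\mathbb E_{k(r)}q_\eps(y)|\,\frac{dr}r\to0 .
\]
Apply Section \ref{sec.slices} to these slices. Since $y\in T_\eps$, Proposition \ref{pot.prop} gives $\int_{\tau_1}^{\tau_2}\cN\ge w'(\tau_2-\tau_1)$ on every interval avoiding the $t_{ij}$. So $\cN>N$ almost everywhere, and then $\cN\ge N+2$ by \eqref{parity}. Now \eqref{identity} yields $\theta\ge\alpha(N+2)$, a contradiction. This proves \eqref{sandwich}.

\smallskip
\emph{The gaps \eqref{gaps}.} Assume either that $\kappa$ is odd and $\theta<3$, so that $N=1$, or that $\kappa=0$ and $\theta<4$, so that $N\in\{0,2\}$. Put $N':=\max\{N,1\}$, and fix $t$ with $N'<t<2\beta_0N'$. Since $\int_Qp_\eps\to w\le N'$, the set $Q\cap\{p_\eps\le t\}$ has measure at least $1-N'/t-o(1)$. By \eqref{many}, we can fix $K$ and choose $y_\eps\in\cG_{\eps,K}$ with $p_\eps(y_\eps)\le t$.

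Now take any $\alpha\in(0,1)$. Lemma \ref{deg.lem} gives $\sum_i|\kappa_i|<2N'$. This sum has the parity of $\kappa$, so in each case it is at most $N$. There are three possibilities: all the $\kappa_i$ vanish; or $N=1$ and the only nonzero one equals $1$; or $N=2$ and the nonzero ones are $1$ and $-1$. In all of them $\cN\le N$, so \eqref{identity} gives
\[
\theta\le N+C_K(1-\alpha).
\]
As $K$ does not depend on $\alpha$, we conclude that $\theta=N$. The case $N=0$ is excluded by $\theta>0$, and \eqref{gaps} follows.
\end{proof}

\begin{remark}\label{sharp}
The standard vortex has $\theta=w=\kappa=1$. For each integer $k\ge2$ and each $\theta\in[k,k(k+1)/2)$, \cite[Proposition 6.1]{PS} provides solutions in a three-dimensional ball with degree $k$ and energy density $\theta$. They extend trivially to higher dimensions. The odd values of $k$ already cover $[3,\infty)$.

By \cite[Theorem 1]{DDMR}, on each slice these solutions are uniformly close to a product of $k$ standard vortices, whose mutual distances are much larger than their core size. Hence $w\ge k$. Taking $k=\lfloor\theta\rfloor$ gives $w=\kappa=N=\lfloor\theta\rfloor$ for any prescribed $\theta\ge2$. We do not know whether all the values allowed by \eqref{gaps} occur when $\kappa=0$.
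\end{remark}

\section{Integrality along curves of critical values}

In this section $M$ is closed. We use $L$ as the parameter, so that $\eps=e^{-L}$, and write
\[
E(L,u):=E_\eps(u),\qquad \Pi(L,u):=\frac{\partial E}{\partial L}(L,u)=\int_M\frac{2W(u)}{\eps^2}.
\]

\begin{lemma}\label{sard}
Let $c(L)$ be locally absolutely continuous. For almost every $L$, every solution $u$ of \eqref{gl} with $E(L,u)=c(L)$ satisfies $\Pi(L,u)=c'(L)$.
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the zero set of the map
\[
\R\times C^{2,1/2}(M;\R^2)\to C^{0,1/2}(M;\R^2),\qquad(L,u)\mapsto\Delta u+e^{2L}(1-|u|^2)u .
\]
This map is Fredholm. It is also real-analytic, being polynomial in $u$ and $e^{2L}$; no analyticity of the metric is involved. By Lyapunov--Schmidt reduction, near each of its points $\mathcal Z$ is a real-analytic subset of a finite-dimensional analytic submanifold. Such a set is a countable union of analytic submanifolds \cite{BM}. Moreover, $\mathcal Z$ is $\sigma$-compact, by the bound $|u|\le1$ and Schauder estimates. Thus $\mathcal Z$ is the union of countably many smooth finite-dimensional manifolds $\Sigma_j$.

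Since $u$ is critical at each point of $\Sigma_j$, we have $dE=\Pi\,dL$ on $\Sigma_j$. By Sard's theorem, almost every real number is a regular value of all the functions $L|_{\Sigma_j}$. Near a regular point we can use $L$ as one of the coordinates on $\Sigma_j$. The identity $dE=\Pi\,dL$ then says that $E=\psi(L)$ and $\Pi=\psi'(L)$ for a smooth function $\psi$ of one variable.

Countably many such charts cover all the regular points. For each of the resulting functions $\psi$, we have $c'=\psi'$ almost everywhere on $\{c=\psi\}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curve}]
View $c$ as a function of $L\ge L_0>0$. Let $\mathcal L$ be the set of full measure on which $c$ is differentiable and the conclusion of Lemma \ref{sard} holds. Put $\gamma(L):=c(L)/L$, which is bounded, and
\[
\sigma(L):=\frac{c(L)}L-c'(L)=-L\gamma'(L).
\]
For $L\in\mathcal L$, every solution at the level $c(L)$ satisfies
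\begin{equation}\label{defect}
\sigma(L)=\pi\big(\mu_\eps(M)-\lambda_\eps(M)\big).
\end{equation}
Such solutions exist by assumption, and total masses pass to the limit because $M$ is compact. So Corollary \ref{criterion} shows that the negative part of $\sigma(L)$ tends to zero as $L\to\infty$ in $\mathcal L$. On the other hand,
\[
\int_{L_0}^T\sigma\,\frac{dL}L=\gamma(L_0)-\gamma(T)=O(1).
\]
It follows that $\int_{L_0}^T|\sigma|\,dL/L=o(\log T)$.

By Chebyshev's inequality, each set $\{|\sigma|>1/j\}$ has density zero in the variable $\log L$. A diagonal argument gives a subset of $\mathcal L$ of density one along which $\sigma\to0$. Let $\mathcal E$ be the corresponding set of parameters $\eps$. By \eqref{defect}, every limit along $\mathcal E$ has $\lambda(M)=\mu(M)$. Since $\lambda\le\mu$, we get $\lambda=\mu$, and Corollary \ref{criterion} completes the proof.
\end{proof}

\begin{remark}
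If $c(L)/L$ converges, then $\int_{L_0}^T\sigma\,dL=o(T)$. The same proof then gives a set of density one in the variable $\leps$ itself.
\end{remark}

\appendix
\section{Known estimates}

We list the estimates for solutions that were used above. They are due to \cite{BBO,BOS,LR2,St2,PS}, and are stated for general metrics as A.1--A.5 in the appendix of \cite{PS}. Let $u=u_\eps$ be as in Theorem \ref{asymp}, with $\eps$ small. The constants are uniform for $x$ in a compact set $\mathcal K$ and $r\le r_0(\mathcal K)$.

The monotonicity formula gives
\begin{equation}\label{mono}
\frac d{dr}\Big(e^{Cr^2}\,\frac{\mu_\eps(\cB_r(x))}{r^m}\Big)\ge\frac1L\,\frac{\lambda_\eps(\cB_r(x))}{r^{m+1}},
\end{equation}
and in particular $E_\eps(u;\cB_r(x))\le Cr^mL$. We have the pointwise bounds
\begin{equation}\label{ptwise}
|u|\le1+C\eps^2,\qquad|du|^2\le\frac{1-|u|^2}{\eps^2}+C .
\end{equation}
The clearing-out theorem states that
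\begin{equation}\label{clear}
E_\eps(u;\cB_r(x))\ge c\,r^m\log(r/\eps)\quad\text{if }x\in\cV\text{ and }r\ge\eps .
\end{equation}
The potential energy and the modulus satisfy
\begin{equation}\label{bos}
\int_{\mathcal K}\Big(|d|u||^2+\frac{W(u)}{\eps^2}\Big)\le C .
\end{equation}
More precisely, a solution on a unit coordinate ball $B_1$ with energy $E=O(L)$ has $\int_{B_{1/2}}W(u)/\eps^2\le C\frac EL\log(2+\frac EL)$. Rescaling this bound and using \eqref{mono}, we obtain, for each $\alpha\in(0,1)$ and $s=\eps^\alpha$,
\begin{equation}\label{bos.loc}
\lambda_\eps(B_s(x))\le C_\alpha\,\mu_\eps(B_{2s}(x)).
\end{equation}

\end{document}
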